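\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\HH}{\mathbb H^3}
\title[A local converse to Fried's theorem]
{The ordinary Fried conjecture locally characterizes hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a local converse to Fried's theorem on every closed oriented
hyperbolic three-manifold. A metric near the hyperbolic one satisfies the
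ordinary Fried conjecture for all acyclic unitary representations if and
only if it has constant curvature. For every other nearby metric, the ratio
of the Ruelle zeta value at zero to the squared analytic torsion tends to
zero along a sequence of acyclic unitary characters of one finite cover.
\end{abstract}
\maketitle

\section{The statement}
We determine which metrics near a hyperbolic metric in dimension three
satisfy Fried's conjecture. Let $(\Sigma,g)$ be a closed oriented
negatively curved three-manifold, and let $\rho$ be a finite-dimensional
unitary representation of $\pi_1(\Sigma)$. It is \emph{acyclic} if
$H^\bullet(\Sigma;\rho)=0$. The Ruelle zeta function is the meromorphic
continuation~\cite{DZ,DGRS} of the product
\[
 Z_{g,\rho}(s)=\prod_\gamma\det\bigl(1-\rho(\gamma)e^{-s\ell_g(\gamma)}\bigr),
 \qquad\operatorname{Re}s\gg1,
\]
over primitive oriented closed geodesics. Let $T_\rho(\Sigma)$ be the
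Ray--Singer torsion. For hyperbolic $g$ and every acyclic unitary $\rho$,
Fried~\cite{F86} proved that $Z_{g,\rho}$ is holomorphic at zero and
\begin{equation}\label{Fried}
 |Z_{g,\rho}(0)|=T_\rho(\Sigma)^2 .
\end{equation}
The ordinary Fried conjecture asserts the same in variable negative
curvature. See~\cite{F95} and \cite[Conjecture~9]{Zw}.

Dang--Guillarmou--Rivi\`ere--Shen~\cite[Theorem~3]{DGRS} proved
\eqref{Fried} in a neighborhood of a hyperbolic metric $g_0$ that depends
on $\rho$. The deformation invariance of Chaubet--Dang's dynamical
torsion~\cite[Theorem~9 and (6.8)]{CD} gives the following fact, which we
shall use. If $g$ is joined to $g_0$ through negatively curved metrics,
then \eqref{Fried} holds for each acyclic unitary $\rho$ for which zero is
not a Pollicott--Ruelle resonance. Becker--Lawton~\cite{BL} recently
disproved the conjecture by making a resonance cross zero. They work on a
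manifold with $b_1=1$ and deform $g_0$ in a chosen conformal direction.
Their metric varies with their character.

We show that the conjecture fails for every nearby metric to which Fried's
theorem does not apply.

\begin{theorem}\label{main}
Let $(\Sigma,g_0)$ be a closed oriented hyperbolic three-manifold. There
are $N\in\mathbb N$ and $\varepsilon_0>0$ such that the following holds for
every smooth metric $g$ with $\|g-g_0\|_{C^N}<\varepsilon_0$.
\begin{enumerate}
\item The identity \eqref{Fried} holds for all acyclic unitary $\rho$ if
and only if $g$ has constant curvature.
\item If the curvature is not constant, there are a finite cover $\Sigma'$
and acyclic unitary characters $\chi_j\to\mathbf1$ of $\pi_1(\Sigma')$ such
that $Z_{g,\chi_j}$ is holomorphic at zero and
\[
 \frac{|Z_{g,\chi_j}(0)|}{T_{\chi_j}(\Sigma')^2}\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

Inducing a representation from a finite cover preserves the zeta function,
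the cohomology and the torsion. So (1) follows from (2) and Fried's
theorem. The cover in (2) depends on $g$. We make no claim about metrics
far from $g_0$. The theorem does not contradict the corrected conjectures
of~\cite{CD,BS}.

The proof attaches to $g$ a quadratic form $r_g$ on
$H^1(\Sigma';\mathbb R)$. Its null cone is tangent to the set of characters
with a resonance at zero. Its first variation at $g_0$ is the pairing that
Ceki\'c--Delarue--Dyatlov--Paternain~\cite{CDDP} used to show that the
order at zero of the untwisted zeta function depends on the metric. See
\cite{HT} for the generic order. We join two equidistributed
Kahn--Markovi\'c surfaces~\cite{KM,AA} by many arcs and obtain a cover on
which $r_g$ is indefinite. We then show that the resulting resonant
characters cannot all be nonacyclic.

We take from~\cite{BL} the idea of a crossing near the trivial character
and the algebra of the resonant complex at a crossing. We pass from a
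linear estimate to local rigidity by interpolation, following
Guillarmou--Lefeuvre~\cite{GL}.

Section~\ref{sec:flux} constructs $r_g$, with estimates that are uniform in
the cover. Section~\ref{sec:value} computes the zeta value at a crossing
and proves the theorem. Appendix~\ref{app} proves the uniform estimate and
constructs the covers.

\textbf{AI statement.} This paper was written by an AI system. It has not
been refereed or formalized.

\section{The flux form and the crossing}\label{sec:flux}
To prove Theorem~\ref{main}(2) we may replace
$\Sigma=\Gamma\backslash\HH$ by a fixed finite cover. We choose it in
Appendix~\ref{app}. In particular $\Sigma$ fibers over the circle, and we
fix a closed one-form $\zeta$ defining the fibration.
A \emph{$\lambda$-cover} is a connected finite cover $\Sigma'$ whose first
positive scalar Laplace eigenvalue is at least $\lambda>0$. No gap is
assumed on one-forms. Norms are taken with respect to $g_0$, and
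$\|\cdot\|$ is the $L^2$ norm. In Sections~\ref{sec:flux}
and~\ref{sec:value}, all integrals over $\Sigma'$ and its sphere bundle are
divided by $\vol(\Sigma')$. Constants in this section depend only on
$\Sigma$ and $\lambda$.

Let $\pi:M'\to\Sigma'$ be the unit cotangent bundle of $g_0$, identified
with the unit tangent bundle. We write $M$ when $\Sigma'=\Sigma$. Radial
projection carries the contact form of $g$ to a form $\alpha_g$ on $M'$,
with Reeb field $X_g$ and Lie derivative $L_g$. We write $\alpha_0$ for
$\alpha_{g_0}$. Fix a large integer $k$ and put $h=g-g_0$ and
$\tau=\|h\|_{C^k}$. Then
\begin{equation}\label{alpha}
 \alpha_g=(1+a+O(\tau^2))\alpha_0,\qquad a(x,v)=\tfrac12h_x(v,v).
\end{equation}
A form is \emph{horizontal} if it is killed by $\iota_{X_g}$. A two-form
$\beta$ with $d\alpha_g\wedge\beta=0$ is horizontal. Also
$\alpha_g\wedge\pi^*\vol=0$. Fiber integration is normalized by
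$d\pi_*=\pi_*d$ and $\int_{M'}=\int_{\Sigma'}\pi_*$. We fix a closed
two-form $\psi$ on $M$ with $\pi_*\psi=1$. Finally $J(x,v)=(x,-v)$ and
$u_*=J^*\bar u$.

For a closed complex one-form $\theta$ on $\Sigma'$, put
\[
 d_\theta=d+i\theta\wedge,\qquad L_\theta=L_g+i\theta(X_g),\qquad
 \chi_\theta(\gamma)=e^{-i\int_\gamma\theta},\qquad|\theta|=\|\theta\|_{C^k}.
\]
We call $\theta$ acyclic if $\chi_\theta$ is. Then $d_\theta$ is exact on
$M'$ as well. By the Wang sequence, $y\zeta$ is acyclic outside a discrete
set of $y\in\mathbb C$. Hence the nonacyclic forms make up a proper
analytic subset of any finite-dimensional space containing $\zeta$. For
real $\theta$, let $Q(\theta)$ be the squared $L^2$ norm of its harmonic
representative.

Appendix~\ref{app} defines anisotropic Sobolev spaces
$\cH_2\subset\cH_1\subset\cH_0$ of forms on $M'$, with norms
$\|\cdot\|_j$. Consecutive orders differ by one, and $\|\cdot\|_-$ denotes
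a fixed Sobolev norm of much lower order. Resonant states near zero, and
the continued resolvent applied to smooth forms, lie in $\cH_2$. Every
element of $\cH_0$ killed by $L_\theta$ is a resonant state. The map
$\pi_*:\cH_0\to L^2$ and the pairing $\int u\wedge u'_*$ on
$\cH_0\times\cH_0$ are bounded. For small $\tau$,
\begin{equation}\label{high}
 \|u\|_j\le C(\|L_gu\|_j+\|u\|_-),\qquad u\in\cH_{j+1},\quad j=0,1 .
\end{equation}
All these bounds are uniform in the cover. The appendix also proves the
following estimate.

\begin{lemma}\label{uniform}
Let $\tau$ be small and $j\in\{0,1\}$. On every $\lambda$-cover, all
two-forms $\beta\in\cH_{j+1}$ and functions $f\in H^1(\Sigma')$ satisfy
\[
 \|\beta\|_j\le C\bigl(\|L_g\beta\|_j+\|d\beta\|_-+\|d\alpha_g\wedge\beta\|_-
 +\|\pi_*\beta\|+\|\pi_*(\alpha_g\wedge\beta)-df\|\bigr).
\]
\end{lemma}

We call the one-form $b=\pi_*(\alpha_g\wedge\beta)$ the \emph{flux} of
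$\beta$. From now on $\Sigma'$ is a $\lambda$-cover, and $\tau$ and
$|\theta|$ are smaller than a constant $\varepsilon$. For acyclic $\theta$,
consider the system
\begin{equation}\label{system}
 d\alpha_g\wedge\beta=0,\qquad d_\theta\beta=z\,\pi^*\vol,
 \qquad\beta\in\cH_2,\quad z\in\mathbb C .
\end{equation}
Both $\pi_*\beta$ and $b$ are $d_\theta$-closed. So $\pi_*\beta=0$ and
$b=d_\theta f$ for a unique $f$. Let $m$ be the mean of $f$.
Wedging the second equation with $\psi$ and integrating gives
$|z|\le C|\theta|\|\beta\|_0$. Hence
$\|L_g\beta\|_1+\|d\beta\|_-\le C|\theta|\|\beta\|_1$. The spectral gap and
$df=b-if\theta$ give
\[
 \|f-m\|_{H^1}\le C(\|\beta\|_0+|\theta||m|),\qquad
 \|b-df\|\le C|\theta|(|m|+\|\beta\|_0).
\]
For small $\varepsilon$, Lemma~\ref{uniform} now gives
\begin{equation}\label{apriori}
 \|\beta\|_1+\|f-m\|_{H^1}\le C|\theta||m|,\qquad|z|\le C|\theta|^2|m| .
\end{equation}
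Thus a solution is determined by $m$.

Suppose that zero is not a scalar resonance. This is automatic for real
acyclic $\theta$ \cite[Lemma~7.4]{DGRS}. Then \eqref{system} has a nonzero
solution of the form
\begin{equation}\label{form}
 \beta=d_\theta u+\pi^*\eta .
\end{equation}
Indeed, if there is a horizontal resonant one-form $u\ne0$ at zero, take
$\eta=0$ and $z=0$. Here $\beta\neq0$, since a primitive of $u$ would be a
scalar resonant state. Otherwise take $z=1$, choose $\eta$ with
$d_\theta\eta=\vol$, and solve $L_\theta u=-\iota_{X_g}\pi^*\eta$ with $u$
horizontal. In both cases $\beta$ is horizontal. So
$d\alpha_g\wedge\beta=c\,(d\alpha_g)^2$, and applying $d_\theta$ gives
$L_\theta c=0$. Therefore $c=0$. We define
\[
 p_g(\theta)=z/m .
\]
By construction, \emph{$p_g(\theta)=0$ exactly when zero is a resonance on
horizontal one-forms.}

\begin{proposition}\label{pr}
The function $p_g$ is real on real acyclic forms, where it satisfies
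\begin{equation}\label{quartic}
 \bigl|p_g(\theta)+\tfrac1{8\pi}Q(\theta)^2\bigr|\le C(\tau+|\theta|^5).
\end{equation}
For each $\omega\in H^1(\Sigma';\mathbb R)$ there is a unique closed
two-form $\beta_g(\omega)\in\cH_2$ whose flux has class $\omega$ and which
satisfies $d\alpha_g\wedge\beta_g(\omega)=0$ and $\pi_*\beta_g(\omega)=0$.
The bilinear form
\begin{equation}\label{rdef}
 r_g(\omega,\omega')=\int\beta_g(\omega)\wedge\pi^*\omega'\wedge\psi
\end{equation}
is real and symmetric. Writing $r_g(\omega)=r_g(\omega,\omega)$, we have
\begin{equation}\label{firstorder}
 |r_g(\omega)-R(\omega)|\le C\tau^2Q(\omega),\qquad
 R(\omega)=-\int a\,\alpha_0\wedge\beta_{g_0}(\omega)\wedge\beta_{g_0}(\omega)_* .
\end{equation}
Let $\mathcal V\ni\zeta$ be a finite-dimensional space of real closed
forms. If $t_j\omega_j\in\mathcal V$ are acyclic, $t_j\to0^+$ and
$\omega_j\to\omega$, then
\begin{equation}\label{tangent}
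 t_j^{-2}p_g(t_j\omega_j)\longrightarrow-r_g(\omega).
\end{equation}
If $p_g\not\equiv0$ on $\mathcal V$, it extends holomorphically to
$\{\theta\in\mathcal V\otimes\mathbb C:|\theta|<\varepsilon\}$, with
$|p_g|\le C|\theta|^2$.
\end{proposition}

\begin{proof}
Let $\theta$ be real. Let $\beta,\beta'$ have the form \eqref{form}, with
$d\alpha_g\wedge\beta=d\alpha_{g'}\wedge\beta'=0$. Their fluxes $b,b'$ are
taken with respect to $g$ and $g'$. The forms $\alpha_g\wedge\beta$ and
$\alpha_{g'}\wedge\beta'$ are $d_\theta$-closed. The map $J$ reverses both
$\alpha_{g'}$ and the fiber orientation, so
$\pi_*(\alpha_{g'}\wedge\beta'_*)=\bar b'$. Stokes' formula gives
\begin{equation}\label{green}
 \int\alpha_{g'}\wedge\beta\wedge\beta'_*=\int\eta\wedge\bar b',\qquad
 \int\alpha_g\wedge\beta\wedge\beta'_*=\int\bar\eta'\wedge b .
\end{equation}
For solutions of \eqref{system} with $m=m'=1$, the right sides are
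$-p_g(\theta)$ and $-\overline{p_{g'}(\theta)}$. Taking $g'=g$ shows that
$p_g$ is real. Taking $g'=g_0$ and using \eqref{apriori} gives
$|p_g-p_{g_0}|\le C\tau$. We show in the appendix that
\begin{equation}\label{hyperbolicp}
 p_{g_0}(\theta)^{-1}=-8\pi\langle\Delta_\theta^{-2}1,1\rangle,
 \qquad\Delta_\theta=d_\theta^*d_\theta .
\end{equation}
The lowest eigenvalue of $\Delta_\theta$ is $Q(\theta)+O(|\theta|^3)$, with
eigenfunction $1+O(|\theta|)$ in $L^2$. The others exceed $\lambda/2$. This
proves \eqref{quartic}.

Let $\beta_j$ solve \eqref{system} for $\theta=t_j\omega_j$ and $m=1/t_j$.
By \eqref{apriori}, it is bounded in $\cH_1$, and its flux is
$df_j+i\omega_j+O(t_j)$. Each limit point in $\cH_0$, divided by $i$, has
the properties required of $\beta_g(\omega)$. Acyclic forms are dense, so
$\beta_g(\omega)$ exists for every $\omega$. Lemma~\ref{uniform} gives
uniqueness, hence linearity and reality. It also gives
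$\|\beta_g(\omega)\|_1^2\le CQ(\omega)$. We conclude that
\begin{equation}\label{limit}
 \beta_j\to i\beta_g(\omega)\quad\text{in }\cH_0 .
\end{equation}
Since $\pi_*\beta_g(\omega)=0$, the form $\beta_g(\omega)$ has a
decomposition \eqref{form} with $\theta=0$ and $\eta$ closed. Thus
$r_g(\omega,\omega')=\int\eta\wedge\omega'$, and \eqref{green} proves
symmetry. It also shows that
$\int\alpha_g\wedge\beta_j\wedge\beta_{j*}=-t_j^{-2}p_g(t_j\omega_j)$
tends to $r_g(\omega)$. This is \eqref{tangent}.

By \eqref{quartic}, $r_{g_0}=0$. So \eqref{green} with $g'=g_0$ gives
\[
 r_g(\omega)=\int(\alpha_0-\alpha_g)\wedge\beta_g(\omega)\wedge\beta_{g_0}(\omega)_* .
\]
Lemma~\ref{uniform} at $g_0$, with $j=0$, gives
$\|\beta_g(\omega)-\beta_{g_0}(\omega)\|_0\le C\tau\|\beta_g(\omega)\|_1$.
Together with \eqref{alpha}, this proves \eqref{firstorder}.

Finally, consider the complex $\theta$ that are nonacyclic or have a
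horizontal zero resonance in degree zero or one. They form an analytic set,
which is proper if $p_g\not\equiv0$. Off this set the solution with $z=1$
depends holomorphically on $\theta$. The bound \eqref{apriori} and
Riemann's extension theorem finish the proof.
\end{proof}

The next proposition chooses the cover. It is proved in
Appendix~\ref{app}. Property (i) produces crossings. Properties (ii) and
(iii) will show that some of them are acyclic.

\begin{proposition}\label{cover}
There are $\lambda,\delta,C>0$, an integer $n\ge2$, a holomorphic vector
field $\Xi=\sum_{i=1}^n\Xi_i(y,x)\partial_{x_i}$ on
$\mathbb C\times\mathbb C^n$, and a nonzero value
$\mathbf v\in\mathbb C^n$ of its lowest homogeneous part $\Xi^0$, with the
following property. Let $h\ne0$ be divergence free, with trace of mean
zero. Suppose that $\tau$ is small and $\|h\|_{H^{-1/2}}\ge\tau^{1+\delta}$.
Then some $\lambda$-cover carries a linear family of real closed forms
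$\theta(y,x,w)$, $(y,x,w)\in\mathbb R\times\mathbb R^n\times\mathbb R$,
such that:
\begin{enumerate}
\item[(i)] The form $r_g$ takes both signs on $H^1(\Sigma';\mathbb R)$.
\item[(ii)] We have $\theta(y,0,0)=y\zeta$ and $|\theta|\le C|(y,x,w)|$.
In these coordinates $Q(0,x,w)\ge C^{-1}|(x,w)|^2$, and the bilinear form
of $Q$ satisfies $|Q((0,\mathbf v,0),(0,0,1))|\ge C^{-1}$.
\item[(iii)] The local flow of $\Xi$, with $w$ fixed, preserves the set of
complex parameters for which $\theta(y,x,w)$ is not acyclic.
\end{enumerate}
\end{proposition}

\section{Acyclic crossings and the ordinary value}\label{sec:value}
In the next proposition the metric and the cover are fixed, and constants
may depend on them.

\begin{proposition}\label{value}
Let $\theta_j=t_j\omega_j\in\mathcal V$ be acyclic, with $t_j\to0^+$ and
$\omega_j\to\omega$. Suppose that $p_g(\theta_j)=0$ and
$r_g(\omega,\cdot)\ne0$. Then, for large $j$, the function
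$Z_{g,\chi_{\theta_j}}$ is holomorphic at zero and
\[
 |Z_{g,\chi_{\theta_j}}(0)|\le Ct_j\,T_{\chi_{\theta_j}}(\Sigma')^2 .
\]
\end{proposition}

\begin{proof}
We drop the subscripts $j$ and $g$. The solution of \eqref{system} with
$m=1/t$ is $\beta=d_\theta u$. By uniqueness, $u$ spans the horizontal
resonant one-forms at zero. Choose $\gamma$ with
$d_\theta\gamma=\alpha\wedge\beta$, and set
\[
 \mathcal B(u)=\int\alpha\wedge d\alpha\wedge u\wedge u_*,\qquad
 \mathcal K=\int\gamma\wedge\alpha\wedge\beta_* .
\]
By acyclicity, $\mathcal K$ does not depend on $\gamma$. We first prove
\begin{equation}\label{BK}
 |\mathcal B(u)|\ge ct^{-2},\qquad|\mathcal K|\le Ct^{-1}.
\end{equation}

Choose $\omega'$ with $r_g(\omega,\omega')\ne0$. By \eqref{rdef} and
\eqref{limit}, the integral
\[
 \int d_\theta u\wedge\pi^*\omega'\wedge\psi
 =i\int\pi^*\theta\wedge u\wedge\pi^*\omega'\wedge\psi
\]
has a nonzero limit. Hence $\|u\|_0\ge c/t$. By \eqref{high}, the forms
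$u/\|u\|_0$ are bounded in $\cH_1$. Each of their limit points in $\cH_0$
is a nonzero closed horizontal form $\hat u=\pi^*\hat\omega+d\phi$. Put
$\hat a=\pi^*\hat\omega(X)$. Then $X\phi=-\hat a$, so
$\phi=-\int_0^\infty\hat a\circ\varphi_{-s}\,ds$ up to a constant, where
$\varphi_s$ is the flow. Stokes' formula gives
\[
 \mathcal B(\hat u)=-\int\phi_*\,\hat a\;\alpha\wedge(d\alpha)^2 .
\]
The real part is a nonzero multiple of the variance
$\int_{\mathbb R}\langle\hat a\circ\varphi_s,\hat a\rangle\,ds$. This
vanishes only if $\hat a$ is a coboundary. In that case $\hat\omega$ would
have no periods, so $\hat u$ would be the differential of a scalar resonant
state and would vanish. This proves the first bound in \eqref{BK}.

The Betti numbers of $M'$ are $1,b_1,b_1+1,b_1+1,b_1,1$, where
$b_1=b_1(\Sigma')$. The small eigenspaces of the twisted Hodge Laplacian on
$M'$ form an acyclic complex with these dimensions. Its differential on
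two-forms therefore has rank two. Identifying the small eigenspaces with
cohomology, this differential is $it\,\omega\wedge{}+o(t)$. The map
$\omega\wedge:H^2(M')\to H^3(M')$ already has rank two, since its image
contains $\pi^*\omega\wedge\psi$ and $\pi^*\vol$. So both small singular
values are at least $ct$. The Hodge primitive $\gamma$ thus satisfies
$\|\gamma\|_0\le C/t$, which proves the second bound.

We now use the algebra of~\cite[Section~2]{BL}. On horizontal forms, put
$D=d_\theta-\alpha\wedge L_\theta$ and $W=d\alpha\wedge$. They commute with
$L_\theta$, and $D^2=-WL_\theta$. Let $V^i$ be the horizontal generalized
resonance space at zero in degree $i$. We have $V^0=V^4=0$ and $V^3=WV^1$.
If $u$ were in the range of $L_\theta$, then $\mathcal B(u)$ would vanish.
Hence $V^1=\mathbb Cu$.

The complex $V^\bullet\oplus\alpha\wedge V^{\bullet-1}$ computes twisted
cohomology~\cite[Theorem~2.1]{DR}, so it is exact. Thus $D:V^2\to V^3$ is
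onto. Its kernel contains $\beta\ne0$, so $\dim V^2\ge2$. The order of $Z$
at zero is $\sum(-1)^i\dim V^i=\dim V^2-2$. If this is positive, we are
done.

Assume that $\dim V^2=2$. For nearby real twists, consider the resonance
spaces in a small disk about zero. In degree one they are spanned by a form
$u$ with $L_\theta u=\ell u$. In degree two they have a continuous basis
$Du,v$ with $Dv=Wu$. Write $L_\theta v=\ell'v+qDu$. Applying $D$ gives
$\ell'=(1+q)\ell$. Therefore
\[
 Z(s)=G(s)\,\frac{s+(1+q)\ell}{s+\ell},
\]
where $G$ is holomorphic and nonzero near $s=0$, and continuous in the
twist. We may enlarge $\mathcal V$ so that $r_g|_{\mathcal V}\ne0$. Then
acyclic twists with $\ell\ne0$ are dense, by Proposition~\ref{pr}. For
these twists $V^1=V^3=0$. Exactness makes the nilpotent map $L_\theta$
injective on $V^2$, so $V^2=0$. Zero is then not a resonance, and
\eqref{Fried} holds. By continuity, $|G(0)(1+q)|=T^2$ at the crossing,
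where $\ell=0$. There we obtain
\[
 |Z(0)|/T^2=|1+q|^{-1}.
\]
At the crossing, $d_\theta v=d\alpha\wedge u+q\,\alpha\wedge\beta$. Hence
$d_\theta(v-\alpha\wedge u)=(1+q)\,\alpha\wedge\beta$. Since horizontal
five-forms vanish, Stokes' formula gives
\[
 (1+q)\mathcal K=\int v\wedge\alpha\wedge\beta_*
 =\int d_\theta v\wedge\alpha\wedge u_*=-\mathcal B(u).
\]
Thus $|Z(0)|/T^2=|\mathcal K/\mathcal B(u)|\le Ct$, by \eqref{BK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $N$ large in terms of $k$ and $\delta$. Suppose that (2) fails for
metrics $g_j\to g_0$ in $C^N$, none of constant curvature. By the slice
theorem~\cite[Section~2]{GKL}, we can apply diffeomorphisms and rescale so
that $h_j=g_j-g_0$ is divergence free, has trace of mean zero, and tends to
zero in $C^{N-1}$. The diffeomorphisms solve an elliptic system and are
smooth. We have $h_j\ne0$. Interpolation between $H^{-1/2}$ and $C^{N-1}$
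gives $\|h_j\|_{H^{-1/2}}\ge\tau_j^{1+\delta}$ for large $j$. Take the
covers of Proposition~\ref{cover}.

Fix $j$. Choose closed forms $\omega_\pm$ with
$\pm r_{g_j}(\omega_\pm)>0$. Let $\mathcal V$ be spanned by these and the
forms $\theta(y,x,w)$. The form $r_{g_j}$ is nondegenerate on the span of
$\omega_\pm$. So there is an open convex cone $\mathcal C\ni\omega_\pm$
such that $r_{g_j}(\omega,\cdot)\ne0$ for all nonzero
$\omega\in\overline{\mathcal C}$. Since (2) fails,
Proposition~\ref{value} shows that every zero of $p_{g_j}$ in $\mathcal C$
close to the origin is nonacyclic.

By \eqref{tangent}, $p_{g_j}$ changes sign in $\mathcal C$ arbitrarily near
the origin. Its zeros there have real codimension one. Hence the complex
analytic set of nonacyclic zeros of $p_{g_j}$ has codimension one at the
origin. Intersect it with the complex family $\theta(y,x,w)$. We obtain a
ball $\mathbb B\subset\mathbb C^{n+2}$, independent of $j$, and an analytic
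hypersurface $Y_j\subset\mathbb B$ through the origin. It consists of
nonacyclic parameters at which $p_{g_j}=0$.

The nonacyclic parameters form a proper analytic set, so $Y_j$ is locally
a union of its irreducible components. By (iii), the local flow of $\Xi$
preserves $Y_j$.

Now let $j\to\infty$ along a subsequence. The quadratic forms in (ii)
converge to a form $Q$ on $\mathbb C^{n+2}$. Its rank is at least three, so
it is irreducible. By Proposition~\ref{pr} and Montel's theorem, $p_{g_j}$
converges locally uniformly in $\mathbb B$ to a holomorphic function $p$.
By \eqref{quartic}, the lowest homogeneous part of $p$ is $-Q^2/(8\pi)$.
In particular the $Y_j$ have locally bounded volume. By Bishop's
theorem~\cite{Bi}, a subsequence converges to a hypersurface $Y$ with
$0\in Y\subset\{p=0\}$. The flow of $\Xi$ preserves $Y$.

Let $\Phi$ be a reduced equation for $Y$ at the origin. It divides both $p$
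and $\Xi\Phi$. So its lowest homogeneous part is a multiple of $Q$ or
$Q^2$, and $Q$ divides
\[
 \Xi^0Q=2Q\bigl((0,\Xi^0(y,x),0),(y,x,w)\bigr).
\]
This polynomial has degree at most one in $w$, whereas $Q$ has degree two
in $w$. It must vanish. Its coefficient of $w$ gives
$Q((0,\mathbf v,0),(0,0,1))=0$, which contradicts (ii).
\end{proof}

\appendix
\section{Geometric and spectral inputs}\label{app}

\paragraph{The anisotropic spaces.}
Split a covector on $M$ as $\xi=\xi_0+\xi_u+\xi_s$. The hyperbolic flow
multiplies the norms of the three parts by $1$, $e^t$ and $e^{-t}$. Put
$\mathsf x=|\xi_u|^2/|\xi|^2$. Let $\mathsf m(\mathsf x)$ be smooth and
nonincreasing, equal to a large constant $m_0$ for $\mathsf x\le2/3$ and to
$-m_0$ for $\mathsf x\ge3/4$. Let $\cH_j$ be the Sobolev space of variable
order $\mathsf m+j$. The map $J$ exchanges $\xi_u$ and $\xi_s$, and
$\mathsf x\le1/2$ on covectors annihilating the fibers. This gives the
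bounds on the pairing and on $\pi_*$.

Along the hyperbolic flow, $\dot{\mathsf x}\ge2\mathsf x(1-\mathsf x)$. So
$\mathsf m$ is nonincreasing along all nearby flows. For large $m_1$, the
function $(\mathsf m+j)\log|\xi|-m_1\mathsf x$ decreases at a rate at least
$m_0/2$ near $\{\xi_0=0\}$, again for all nearby flows. Elsewhere $L_g$ is
elliptic. The sharp G\aa rding argument of Faure--Sj\"ostrand~\cite{FS}
with this escape function gives \eqref{high} and the stated properties of
resonant states. All operators in that argument can be chosen on $M$, with
kernels supported near the diagonal. In each chart they lift to a cover as
the same operator tensored with the identity. The constants are therefore
independent of the cover.

\medskip
\paragraph{The hyperbolic two-forms.}
Here $g=g_0$. Let $e^1,e^2$ and $\epsilon^1,\epsilon^2$ be the horizontal
and vertical Sasaki coframes on $\ker\alpha_0$, parallel along the flow.
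Then $Le^i=\epsilon^i$ and $L\epsilon^i=e^i$. Put
\[
 \Theta_0=e^1\wedge e^2,\qquad
 \Theta_1=\epsilon^1\wedge e^2+e^1\wedge\epsilon^2,\qquad
 \Theta_2=\epsilon^1\wedge\epsilon^2 .
\]
Let $\beta$ satisfy \eqref{system} and $\pi_*\beta=0$. Then
$L_\theta\beta=z\Theta_0$. Define $c_i$ by
$\Theta_i\wedge\beta=c_i\Theta_0\wedge\Theta_2$. Differentiation gives
\[
 L_\theta c_0=c_1,\qquad L_\theta c_1=2(c_0+c_2),\qquad L_\theta c_2=c_1+z .
\]
Set $c_+=c_2-c_0$ and $c_-=c_0-c_1+c_2$. We have $\int_{S_x}c_0=0$ and
$b=\int_{S_x}c_0\,v^\flat$. Therefore
\begin{equation}\label{div}
 L_\theta c_+=z,\qquad(L_\theta+2)c_-=z,\qquad
 -d_\theta^*b=\int_{S_x}c_1=\int_{S_x}(c_+-c_-).
\end{equation}
For $\operatorname{Re}s>0$, the fiber integral of
$\bigl((L_\theta+s)^{-1}-(L_\theta+s+2)^{-1}\bigr)\pi^*$ is the twisted
periodization of the radial kernel
\[
 \frac{e^{-sr}(1-e^{-2r})}{\sinh^2r}=\frac{2e^{-(s+1)r}}{\sinh r}.
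\]
This operator is $8\pi(\Delta_\theta+s^2+2s)^{-1}$. For real acyclic
$\theta$, we continue to $s=0$ and find
$-\Delta_\theta f=8\pi z\Delta_\theta^{-1}1$. This proves
\eqref{hyperbolicp}.

Write $H_f$ for the harmonic extension to $\HH$ of a distribution $f$ on
$S^2$. The complexified Lie algebra of $G=PSL_2(\mathbb C)$ is spanned by
$\mathsf H,\mathsf E,\mathsf F$ and their conjugates, where
$[\mathsf H,\mathsf E]=\mathsf E$, $[\mathsf H,\mathsf F]=-\mathsf F$ and
$[\mathsf E,\mathsf F]=2\mathsf H$. Here $X=\mathsf H+\bar{\mathsf H}$, and
$\mathsf F,\bar{\mathsf F}$ are the unstable derivatives. The Casimir
element $\Omega=\mathsf H^2-\mathsf H+\mathsf E\mathsf F$ has adjoint
$\bar\Omega$ in every unitary representation. The next lemma extends a
computation of~\cite[Section~3]{CDDP} to Hilbert coefficients. Its proof
uses the horocyclic method of~\cite{DFG}.

\begin{lemma}\label{liouville}
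Let $\beta\in\cH_0$ be a two-form on $M$ with coefficients in any unitary
representation of $\Gamma$. Suppose that $d\beta=0$,
$d\alpha_0\wedge\beta=0$ and $\pi_*\beta=0$. Then its flux is $b=dH_f$ on
$\HH$, for some distribution $f$. Moreover $\beta$ is a universal nonzero
multiple of the pullback of the two-form $\Delta_{S^2}f$ by the backward
endpoint map.
\end{lemma}

\begin{proof}
First let $c\in\cH_{-1}$ be a section of a homogeneous bundle, with
$(X+s)c=0$ and $s>0$. For smooth $\phi$ we have
$\langle c,\phi\rangle=e^{-st}\langle c,\phi\circ\varphi_t\rangle$. All
derivatives of $\phi\circ\varphi_t$ along the weak stable foliation are
bounded for $t\ge0$. On the conormal bundle of this foliation,
$\mathsf m=m_0$. So $\phi\circ\varphi_t$ is bounded in the dual of
$\cH_{-1}$, and $c=0$.

It follows from \eqref{div} that $c_-=0$. It also follows that any
component of $\beta$ killed by $X$ is killed by $\mathsf F$ and
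$\bar{\mathsf F}$. Thus $c_+$ is a distribution of the backward endpoint.
Its fiber integral is harmonic, hence parallel. By \eqref{div} it is also a
divergence, so it vanishes. The Poisson transform is injective, so
$c_+=0$.

The mixed stable--unstable part of $\beta$ has two components of rotation
weight zero. They are measured by $c_+$ and $d\alpha_0\wedge\beta$, and
they vanish. The other two have weight $\pm2$ and are killed by $X$. Each
satisfies $\mathsf Hc=\pm c$ and $\bar{\mathsf H}c=\mp c$. The eigenvalues
of $\Omega$ and $\bar\Omega$ on it are then $0$ and $2$, in some order.
Convolve with a test function on $G$ and use $\Omega^*=\bar\Omega$. This
gives $c=0$.

So $\beta$ is a multiple of $(e^1-\epsilon^1)\wedge(e^2-\epsilon^2)$.
Being closed, it is the pullback of a two-form $\mu$ on $S^2$. Its mass is
zero, so $\mu=\Delta_{S^2}f$. The flux is $\pm d\int B_\xi(x)\,\mu(\xi)$,
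where $B_\xi$ is the Busemann function. Since
$\Delta_{S^2}B_\xi=1-e^{-2B_\xi}$, this equals $\mp4\pi\,dH_f$. Rescale
$f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{uniform}]
Otherwise there are $\lambda$-covers, metrics tending to $g_0$, and pairs
$\beta_i,f_i$ with $\|\beta_i\|_j=1$ for which the right side tends to
zero. By \eqref{high}, $\|\beta_i\|_-\ge c>0$. We may assume that $f_i$ has
mean zero. The gap then bounds it in $H^1$. Regard $\beta_i$ and $f_i$ as
objects on $M$ and $\Sigma$ with coefficients in permutation
representations. Pass to an ultraproduct of these representations. The
inclusion of $\cH_0$ in the low Sobolev space is compact on $M$, so the
limit $\beta$ is nonzero. It satisfies the hypotheses of
Lemma~\ref{liouville}, and its flux is the differential of an $H^1$ section
over $\Sigma$. By that lemma the flux is also coclosed. It therefore
vanishes, and so does $\beta$. This is a contradiction.
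\end{proof}

\paragraph{A local expression for the first variation.}
From now on integrals are not normalized. For
$\phi\in C_c^\infty(S\HH)$, let $I\phi(\xi_-,\xi_+)$ be its integral over
the geodesic with endpoints $\xi_\pm$. Put
\[
 \cQ_\phi(f,f')=\langle\Delta_{\xi_-}\Delta_{\xi_+}I\phi,\ f\otimes f'\rangle .
\]
This definition is M\"obius invariant. Let $\chi_x$ be a fixed radial bump
function of integral one, centered at $x$. Define
\[
 \mathfrak r_x(dH_f,dH_{f'})=\cQ_{\chi_xa}(f,f'),\qquad
 \|\omega\|_x^2=\int_{\HH}e^{-8d(x,x')}|\omega(x')|^2\,dx' .
\]
The form $\mathfrak r_x$ is symmetric because $a\circ J=a$. We claim that
\begin{equation}\label{local}
 |\mathfrak r_x(\omega,\omega')|\le C\tau\|\omega\|_x\|\omega'\|_x .
\end{equation}
Use polar coordinates at $x$. The harmonic extension multiplies spherical
harmonics of degree $l\ge1$ by a function $\phi_l(r)$ increasing from $0$
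to $1$. It solves $(\sinh^2r\,\phi_l')'=l(l+1)\phi_l$, so
$\phi_l'\le l(l+1)r/\sinh^2r$. Hence $\phi_l\ge1/2$ for $r\ge2\log l+C$.
Thus $\|dH_f\|_x$ bounds $f$ in $H^{-7}(S^2)$ modulo constants. This proves
\eqref{local} for large $k$.

Extend $\mathfrak r_x$ to all one-forms by orthogonal projection for the
norm $\|\cdot\|_x$. For any cover $\mathcal N$ of $\Sigma$, finite or not,
$R^{\mathcal N}=\int_{\mathcal N}\mathfrak r_x\,dx$ is then a bounded form
on $L^2$ one-forms. By Lemma~\ref{liouville}, the form $R$ of
\eqref{firstorder} is a universal nonzero multiple of
$R^{\Sigma'}/\vol(\Sigma')$, evaluated on harmonic representatives.

\medskip
\paragraph{The base and its covers.}
We use the following consequences of tameness, Canary's covering theorem,
and the work of Agol and Wise~\cite{Agol,AFW}. The manifold $\Sigma$ has a
fibered finite cover. Every finitely generated $F<\Gamma$ is separable, so
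each compact subset of $F\backslash\HH$ embeds in an intermediate finite
cover. If $F$ has infinite index, it is a virtual fiber group or is convex
cocompact. In the latter case it is a retract of a subgroup of finite
index.

We also use a standard fact about chains of convex sets. Compare~\cite{BC}.
There is $C_0$ such that, if closed convex sets $K_0,\dots,K_n\subset\HH$
satisfy $K_i\cap K_{i+1}\ne\varnothing$ and
$d_i=d(K_{i-1},K_{i+1})\ge2C_0$, then
\begin{equation}\label{chain}
 d(K_0,K_n)\ge\sum_{i=1}^{n-1}(d_i-C_0).
\end{equation}
To see this, start at $x_0\in K_0$ and let $x_{i+1}$ be the point of
$K_{i+1}$ nearest to $x_i$. End at any point of $K_n$. Each $x_{i+1}$ lies
within distance one of $K_i$. So this broken geodesic has bounded Gromov
products at its vertices, and $d(x_i,x_{i+1})\ge d_i-1$. The
local-to-global principle gives \eqref{chain}.

Start with a fibered cover and a quasi-Fuchsian surface subgroup
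$\Lambda$ of its fundamental group~\cite{KM}. Klein combination with a
distant conjugate $\Lambda'$ gives a convex cocompact group
$\Lambda*\Lambda'$. Pass to a finite cover that retracts onto this group
and contains a large neighborhood of its convex core. We rename this cover
$\Sigma$. It has the following properties.
\begin{itemize}
\item It contains disjoint embedded quasi-Fuchsian surfaces $S$ and $U$.
Their homology classes are independent, so $\Sigma\setminus(S\cup U)$ is
connected.
\item There is a retraction $\varpi:\Gamma\to\pi_1S$ that kills $\pi_1U$.
\item The lifts $P$ of $S$ to $\HH$ have equivariant convex neighborhoods
$\hat P$ of bounded width, at mutual distance at least $2C_0$.
\end{itemize}

\begin{lemma}\label{expand}
For every $\lambda_0>0$ there is $\lambda>0$ with the following property.
Let $\mathcal N_i$ be finitely many convex cocompact covers of $\Sigma$,
with repetitions allowed, whose scalar spectra lie in
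$[\lambda_0,\infty)$. Let $K_i\subset\mathcal N_i$ be compact. Then some
$\lambda$-cover contains disjoint copies of the $K_i$, compatibly with the
maps to $\Sigma$. Its volume is at most $\sum_iv(\mathcal N_i,K_i)$, where
each term depends only on the indicated pair.
\end{lemma}

\begin{proof}
Choose $D$ so that each point of $\HH$ is within distance $D$ of two lifts
of $S$. Consider one pair $K\subset F\backslash\HH$. Let $\mathcal Y$ be an
$F$-cocompact convex set containing the preimage of $K$. By separability,
there is $\Gamma'\supset F$ of finite index such that distinct
$\Gamma'$-translates of $\mathcal Y$ are much farther apart than $D+C_0$.

Form the intersection graph of these translates and the sets $\hat P$. Let
$\mathcal T$ be the union of the sets in the component of $\mathcal Y$. Its
stabilizer $F_1$ in $\Gamma'$ acts cocompactly on it, so $F_1$ is finitely
generated. Choose $\Gamma_1$ of finite index, with
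$F_1\subset\Gamma_1\subset\Gamma'$, so that distinct $\Gamma_1$-translates
of $\mathcal T$ are more than $2D$ apart. Call $P$ \emph{protected} if
$\hat P$ is one of the sets making up $\Gamma_1\mathcal T$. The other lifts
miss $\Gamma_1\mathcal Y$.

Suppose that $x$ is within distance $D$ of two protected lifts $P,P'$. By
\eqref{chain}, $\hat P$ and $\hat P'$ meet a common $\Gamma_1$-translate of
$\mathcal Y$. Every segment from $\hat P$ to $\hat P'$ passes near the
midpoint of the shortest one. So $x$ is within distance $3D+2$ of that
translate. Thus, in $\Sigma_1=\Gamma_1\backslash\HH$, every point outside
an embedded neighborhood of $F\backslash\mathcal Y$ is within distance $D$
of an unprotected component of the preimage of $S$.

For each such component $S_1$, let $\Sigma(S_1)$ be the finite cover with
group $\varpi^{-1}(\pi_1S_1)$. The preimage of $S$ in it is one copy of
$S_1$. The preimage of $U$ consists of copies of $U$. Cut $\Sigma_1$ and
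$\Sigma(S_1)$ along $S_1$ and glue them crosswise. Then cut along all these
copies of $U$. Do this for every pair $(\mathcal N_i,K_i)$, and let $n$ be
the total number of copies of $U$ that were cut.

Take the threefold cyclic cover of $\Sigma$ dual to $S$, and cut it along
its three copies of $U$. This is a connected block. Take between $n$ and
$Cn$ blocks. Glue them along the first two copies of $U$ by two
permutations whose Schreier graph belongs to a fixed expander
family~\cite{Lub}. The resulting manifold $E$ satisfies a uniform
Poincar\'e inequality. Glue each of the $n$ cuts above crosswise to the
third cut of a block, and close up the unused cuts. We obtain a connected
cover $\Sigma'$ with the stated volume bound.

There is a uniform $D'$ such that the set of points at distance more than
$D'$ from $E$ embeds in $\bigsqcup\mathcal N_i$. Let $\phi$ have mean zero
on $E$. The Poincar\'e inequality on $E$ and bounded geometry bound its
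$L^2$ norm on the $(D'+1)$-neighborhood of $E$ by $C\|d\phi\|$. A cutoff
and the bound $\lambda_0$ control the rest.
\end{proof}

We transfer harmonic forms to these covers as follows. Let $\vartheta$ be a
compactly supported closed form on a cover $\mathcal N$ as in the lemma.
Its $L^2$ harmonic representative is $\omega=\vartheta-d\phi$, with
$\phi\in H^1$. Cutting off $\phi$ gives compactly supported closed forms
$\omega^c$ with $\omega^c\to\omega$ and $d^*\omega^c\to0$ in $L^2$. On a
$\lambda$-cover, the sum of $n$ disjoint copies of $\omega^c$ is within
$(n/\lambda)^{1/2}\|d^*\omega^c\|$ of its harmonic representative. Hence
inner products of harmonic representatives, divided by $n$, tend to those
on $\mathcal N$ as $K$ exhausts $\mathcal N$. The convergence is uniform in
$n$ and in the cover. For $n=1$, the bound \eqref{local} shows in the same
way that $R^{\Sigma'}$ tends to $R^{\mathcal N}$ on these forms.

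\medskip
\paragraph{Both signs of the first variation.}

\begin{lemma}\label{signs}
There is $\delta>0$ such that, for $h$ as in Proposition~\ref{cover}, some
convex cocompact cover $\mathcal N$ with scalar spectrum in $[3/4,\infty)$
has two compactly supported classes whose harmonic representatives satisfy
$\pm R^{\mathcal N}(\omega_\pm)\ge\tau^{3/2}\|\omega_\pm\|^2>0$.
\end{lemma}

\begin{proof}
Put $\varrho=\tau^{4\delta}$. The exponents $k_0,\dots,k_3$ below do not
depend on $\delta$ or $h$.

\emph{Step 1: the variance.}
For $\phi$ of mean zero on $M$, put
$\Var(\phi)=\int_{\mathbb R}\langle\phi\circ\varphi_s,\phi\rangle\,ds$. By
\cite[Lemma~2.1]{GKL}, every divergence-free symmetric two-tensor $h'$ with
trace of mean zero satisfies $\Var(h'(v,v))\ge c\|h'\|_{H^{-1/2}}^2$. The
central element $\Omega$ preserves this space of tensors, and
$\Omega+\bar\Omega$ is elliptic.

The kernel of $\Omega$ in $L^2(\Gamma\backslash G)$ consists of the
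constants and copies of the irreducible representation generated by a
harmonic one-form. In the latter, each nontrivial $SO(3)$-type occurs once
and the trivial type does not occur. Its symmetric two-tensors are
therefore the symmetrized derivatives of harmonic one-forms. These are
orthogonal to divergence-free tensors. So $\Omega$ is bounded below on our
space, and
\[
 \Var(\Omega a)\ge c\|h\|^2_{H^{-1/2}}\ge c\tau^2\varrho^{1/2}.
\]

\emph{Step 2: two disks.}
Using a fixed partition of unity, write $a$ as the $\Gamma$-periodization
of a finite sum $\sum a_i$ of compactly supported functions. We arrange
that each $Ia_i$ is supported in a product of two separated disks in
$\mathbb C$. Fix $o\in\HH$, and put
\[
 \chi^t=\int_{B(o,t)}\chi_x\,dx,\qquad
 \mathcal L(\Psi)=\iint I(\chi^ta)\,\Delta_{\xi_-}\Delta_{\xi_+}\Psi .
\]
On the space of geodesics,
$\Omega\bar\Omega=\frac1{16}|\xi_--\xi_+|^4\Delta_{\xi_-}\Delta_{\xi_+}$.
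The Liouville density is a multiple of $|\xi_--\xi_+|^{-4}$. Hence
\[
 \sum_i\mathcal L(Ia_i)
 =c\sum_i\int_{\mathbb R}\int_{S\HH}\bigl((\chi^ta)\circ\varphi_s\bigr)\,
 \Omega\bar\Omega a_i\,ds
 =c\Var(\Omega a)+O(\tau^2e^{-c't}).
\]
The last step is exponential mixing. It applies because $a$ has mean zero
and, on the support of $a_i$, the function $\chi^t\circ\varphi_s$ has
bounded derivatives and equals one for $|s|\le t-C$.

Take $t=k_0\log(1/\varrho)$ with $k_0\ge12$ large. Then one of the
functions $\Psi=Ia_i$ has $|\mathcal L(\Psi)|\ge c\tau^2\varrho^{1/2}$.
Average $\Psi$ over disks of radius $\varrho$ in each variable. This
changes $\mathcal L(\Psi)$ by $O(\tau^2t\varrho)$, since
$|I(\chi^ta)|\le C\tau t$. The average is a superposition of products of
indicator functions of disks, with total weight $O(\tau\varrho^{-4})$. So
there are separated disks $D_1,D_2$ of radius $\varrho$ with
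\begin{equation}\label{disks}
 |\cQ_{\chi^ta}(1_{D_1},1_{D_2})|\ge3\tau\varrho^5 .
\end{equation}
The kernel of this form is $O(\tau e^{Ct})$ near $D_1\times D_2$. So there
is $k_1$ such that moving the boundaries of the disks by $\varrho^{k_1}$
changes the value by at most $\tau\varrho^5$.

\emph{Step 3: nearly geodesic surfaces.}
By Al Assal~\cite[Theorem~1.1]{AA}, there are closed connected oriented
$\pi_1$-injective minimal surfaces $\mathcal S_n\to\Sigma$ with the
following properties. They are quasi-Fuchsian with constants tending to
one, and their oriented tangent planes equidistribute. By
Seppi~\cite[Theorem~A]{Se}, their principal curvatures tend uniformly to
zero. We take $n$ large depending on $h$.

In the rest of this proof $P$ denotes a lift of $\mathcal S_n$. Its
$1$-neighborhood $\hat P$ is convex, and its area in a ball of radius $r$
is $O(e^{1.1r})$. Let $D_P\subset S^2$ be the quasidisk on its positive
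side, and put $\omega_P=dH_{1_{D_P}}$. Seen from $x$, one of the two
complementary quasidisks has visual area $O(e^{-2d(x,P)})$. Thus
$|\omega_P(x)|+\|\omega_P\|_x\le Ce^{-2d(x,P)}$.

Let $\sigma$ be the shortest segment between $\hat P$ and $\hat P'$, of
length $d\ge2C_0$. Then
\begin{equation}\label{pair}
 \int_{\HH}e^{d(x,\sigma)/2}\,e^{-2d(x,P)-2d(x,P')}\,dx\le Ce^{-3d/2}.
\end{equation}
Indeed, if the point of $\sigma$ nearest to $x$ is interior, then
$d(x,P)+d(x,P')\ge d+2d(x,\sigma)-C$. These points contribute
$O(de^{-2d})$. Suppose instead that it is the endpoint $x_0\in\hat P$, and
let $x'$ be the foot of $x$ on $P$. Then $d(x,P')\ge d+d(x,x_0)-C$ and
$d(x,x_0)\ge d(x,P)+d(x',x_0)-C$. Integration in normal coordinates gives
$O(e^{-2d})$.

Put $\kappa(P,P')=\int_{\HH}\mathfrak r_x(\omega_P,\omega_{P'})\,dx$. By
\eqref{local} and \eqref{pair}, $|\kappa|\le C\tau e^{-3d/2}$. Suppose that
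$D_P,D_{P'}$ are $\varrho^{k_1}$-close to $D_1,D_2$. Then $\sigma$ lies in
$B(o,\log(1/\varrho)+C)$. By \eqref{pair}, the complement of $B(o,t)$
contributes at most $\tau\varrho^5$ to $\kappa$. So \eqref{disks} gives
\begin{equation}\label{good}
 |\kappa(P,P')|\ge\tau\varrho^5,\qquad\text{with a sign independent of }P,P'.
\end{equation}

The self-interaction
$R_n=\int_{\pi_1\mathcal S_n\backslash\HH}\mathfrak r_x(\omega_P,\omega_P)\,dx$
is an integral over $\mathcal S_n$ of integrals along normal lines. By
\eqref{local}, these converge uniformly to their values for the tangent
geodesic plane. This limit is a continuous function on the Grassmann
bundle. Its mean is zero, since averaging over $\Gamma\backslash G$
replaces $a$ by its mean. Therefore
\begin{equation}\label{self}
 R_n=o(\area\mathcal S_n).
\end{equation}

\emph{Step 4: joining two surfaces.}
For $i=1,2$, consider the oriented tangent planes based within distance one
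of the top of the hemisphere over $D_i$. Let $\mathcal O_i$ consist of
those whose geodesic plane bounds a disk $\frac12\varrho^{k_1}$-close to
$D_i$. The image of $\mathcal O_i$ in the Grassmann bundle of $\Sigma$ has
measure at least $\varrho^{k_2}$.

Put $\ell=40\log(1/\varrho)$. If a nontrivial element of the stabilizer of
$P$ moves a point of $P$ by at most $\ell$, then the limit curve of $P$
contains the fixed points of this element. For large $n$, this confines the
tangent plane to a small neighborhood of a closed null set. So such points
form a vanishing proportion of $\mathcal S_n$. For each $i$, we can
therefore mark $\nu\ge\varrho^{k_3}\area\mathcal S_n$ points of
$\mathcal S_n$ whose tangent planes lift to $\mathcal O_i$ and whose
preimages in $P$ are $\ell$-separated.

Take two copies of $\mathcal S_n$, one for each set of marks, and match the
marks in any way. Join each matched pair by the projection of the geodesic
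segment between the chosen lifts in $\mathcal O_1$ and $\mathcal O_2$. Let
$F$ be the fundamental group of the resulting complex. Its universal cover
maps to $\HH$ as a tree of planes and arcs. The nearest-point projection of
an arc to an adjacent $\hat P$ has bounded diameter. So two arcs with feet
$x,x'$ on one plane are at distance at least $d(x,x')-C$. We may apply
\eqref{chain} along the tree. For each marked point $x\in P$,
\begin{equation}\label{sum}
 \sum_{x'\ne x}e^{-\frac32(d(x,x')-C-C_0)}\le C'e^{-0.4\ell}\le\varrho^{10},
\end{equation}
where $x'$ runs over the marked points of $P$.

By \eqref{chain}, $F$ embeds in $\Gamma$ and is convex cocompact. By
\eqref{sum}, its Poincar\'e series converges at the exponent $3/2$.
Sullivan's formula~\cite{Su} shows that the spectrum of
$\mathcal N=F\backslash\HH$ lies in $[3/4,\infty)$.

Let $\omega_i$ be the sum of $\omega_P$ over the planes of the tree that
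cover the $i$th copy. It is the harmonic representative of the compactly
supported class dual to that copy. By \eqref{pair} and \eqref{sum},
$\|\omega_i\|^2\le C\area\mathcal S_n$. Expand $R^{\mathcal N}$ as a sum
over pairs of planes modulo $F$. The same two estimates bound the pairs
separated by at least two arcs. We obtain
\[
 R^{\mathcal N}(\omega_1\pm\omega_2)
 =2R_n\pm2\sum_{\text{arcs}}\kappa(P,P')+O(\nu\tau\varrho^{10}).
\]
By \eqref{good} and \eqref{self}, these two numbers have opposite signs for
large $n$. Their moduli are at least
$\tau\varrho^{5+k_3}\area\mathcal S_n$. It remains to choose $\delta$ with
$4\delta(5+k_3)<1/2$.
\end{proof}

\paragraph{The vector field.}
Let $A$ be a chain of $n$ copies of $\Sigma$ cut along $S$, glued end to
end. Its boundary consists of two copies of $S$, for every $n$. Let
$\vartheta_1,\dots,\vartheta_n$ be closed forms dual to its copies of $U$,
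supported in the interior. Their periods are independent. Put
$\vartheta_x=\sum x_i\vartheta_i$.

Consider cellular cochains of $A$ twisted by $y\zeta+\vartheta_x$. The
differentials are holomorphic in $(y,x)$, and on $\partial A$ they depend
only on $y$. The restrictions of cocycles form a subspace of
$C^\bullet(\partial A)$. Off the zero set of some holomorphic function
$e(y,x)\not\equiv0$, the dimension of $H^\bullet(A)$ is constant, and this
subspace is the graph of a matrix with holomorphic entries divided by $e$.
The number of entries is bounded independently of $n$. Fix $n\ge2$ larger
than this bound. Linear algebra over the field of meromorphic functions
gives a nonzero field $\Xi=\sum\Xi_i(y,x)\partial_{x_i}$ that kills every
entry. Clear denominators and multiply by $e$. Then $\Xi$ is holomorphic,
and its flow preserves both $\dim H^\bullet(A)$ and the image of
$H^\bullet(A)$ in $H^\bullet(\partial A)$. Fix a nonzero value $\mathbf v$
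of $\Xi^0$.

\begin{lemma}\label{aux}
There is an infinite-volume convex cocompact cover $\mathcal N_*\supset A$
with a real closed form $\vartheta_*$, compactly supported outside $A$,
such that the harmonic representatives of $\vartheta_{\mathbf v}$ and
$\vartheta_*$ are not orthogonal.
\end{lemma}

\begin{proof}
The group $F_A=\pi_1A$ has infinite index and contains a quasi-Fuchsian
surface group. So it is not a virtual fiber group, and it is convex
cocompact. On $F_A\backslash\HH$, put
$\phi=\Delta^{-1}d^*\vartheta_{\mathbf v}$. The harmonic form
$\vartheta_{\mathbf v}-d\phi$ has a nonzero period, so it does not vanish
on any open set.

Use half-space coordinates $(\xi,s)$ near a point of the domain of
discontinuity. There $s^{-2}\phi$ is a bounded Euclidean harmonic function
on $\mathbb R^2\times\mathbb R^4$, with $s$ the radius in $\mathbb R^4$. It
is analytic across $s=0$, and its power series is determined by its
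restriction $\mathsf n(\xi)$ to $s=0$. Thus $\mathsf n\not\equiv0$. Choose
a small disk $B$ on which $\mathsf n$ takes values in an open half-plane
not containing zero.

Choose a conjugate $\Lambda_*$ of $\pi_1S$ whose plane lies deep inside the
half-space over $B$, and whose nontrivial elements send the complement of
this half-space into it. By Klein combination, $F_*=F_A*\Lambda_*$ is
convex cocompact. In $\mathcal N_*=F_*\backslash\HH$, the manifold $A$
embeds and misses the new surface. Let $\vartheta_*$ be dual to that
surface. The $F_*$-orbit of the small quasidisk of $\Lambda_*$ has union
$F_A\cdot B'$, for a set $B'\subset B$ of positive area. The harmonic
representative of $\vartheta_*$ is $\pm dH_{1_{F_A\cdot B'}}$. The Poisson
kernel is a multiple of the coefficient of $s^2$ in the Green function. By
unfolding, the required inner product is a nonzero multiple of
$\int_{B'}\mathsf n\ne0$.
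\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
Let $\lambda_0>0$ be the smaller of $3/4$ and the bottom of the spectrum of
$\mathcal N_*$. Take $\lambda$ from Lemma~\ref{expand}. The harmonic
representatives of $\vartheta_1,\dots,\vartheta_n,\vartheta_*$ on
$\mathcal N_*$ are independent, since the last is nonzero and has no
periods in $A$. Fix a compact set $K_*\subset\mathcal N_*$ containing $A$
and the support of $\vartheta_*$. Take it so large that the transferred
Gram matrix is uniformly positive definite, and the transferred inner
product of Lemma~\ref{aux} stays away from zero. These choices do not
depend on $h$.

Given $h$, take $\mathcal N$ from Lemma~\ref{signs} and a large compact set
$K\subset\mathcal N$. Apply Lemma~\ref{expand} to $K$ and to so many copies
of $K_*$ that their number is at least $\vol(\Sigma')/C$. Transfer
$\omega_\pm$ to $\Sigma'$. On the resulting classes, $R$ has opposite signs
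and $|R|\ge c\tau^{3/2}Q$. For small $\tau$, \eqref{firstorder} gives (i).
Define
\[
 \theta(y,x,w)=y\zeta+\sum_{\text{copies of }K_*}(\vartheta_x+w\vartheta_*).
\]
Property (ii) follows from the choice of $K_*$.

Let $\mathcal A$ be the union of the copies of $A$, and let $\mathcal A'$
be the closure of its complement. By the Mayer--Vietoris sequence, $\theta$
is acyclic exactly when
\[
 H^\bullet(\mathcal A)\oplus H^\bullet(\mathcal A')
 \longrightarrow H^\bullet(\partial\mathcal A)
\]
is bijective. The twist on $\mathcal A'$ does not depend on $x$. The flow
of $\Xi$ preserves the dimension and the image of the first summand. This
proves (iii).
\end{proof}

\end{document}
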